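\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fg}{\mathfrak g}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\title{Hole probabilities of planar Coulomb gases beyond leading order,\\ for holes in arbitrary position}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
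Consider the planar Coulomb gas with $n$ points at $\beta=2$ in a general $C^4$ potential, and an open set $U$ with real-analytic boundary. We prove that $U$ is free of points with probability $\exp(C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+o(\sqrt n))$, and we determine the four coefficients. The hole may lie in the bulk, touch the edge of the droplet, or cut through it. Nothing is assumed about the regularity or the topology of the droplet, before or after conditioning. The proof expresses the free energy through the Brownian loop measure and shows that it is local, up to logarithmic errors, for very general weights.
\end{abstract}

\section{Introduction}

Given $Q:\C\to\R$, the determinantal Coulomb gas is the law
\begin{equation}\label{gas}
\frac1{Z_n}\prod_{1\le j<k\le n}|z_j-z_k|^2\prod_{j=1}^ne^{-nQ(z_j)}d^2z_j
\end{equation}
on $\C^n$. It describes the eigenvalues of random normal matrices, and $Q(z)=|z|^2$ gives the Ginibre ensemble. For large $n$ the points fill a compact set, the droplet. We study the probability $\mathcal P_n$ that an open set $U$ contains none of them. The following is known.
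\begin{itemize}
\item For rotation-invariant $Q$ and $U$, $\log\mathcal P_n$ has an expansion which begins with
\begin{equation}\label{form}
C_1n^2+C_2n\log n+C_3n+C_4\sqrt n .
\end{equation}
See Forrester \cite{F} for the Ginibre ensemble, and Charlier \cite{C1} and Noda \cite{N} for more general potentials and further terms.
\item Without symmetry, Adhikari and Reddy \cite{AR}, Adhikari \cite{A} and Charlier \cite{C2} express $C_1$ through a balayage measure, provided that $\partial U$ lies in the droplet. The paper \cite{C2} raises two problems. The first is to show that the expansion keeps its form without symmetry. The second is to treat holes that cross the edge of the droplet.
\item A crossing hole creates a new free boundary. Armstrong, Serfaty and Zeitouni \cite{ASZ} studied the resulting obstacle problem, and Byun \cite{By} recently found $C_1$ for the Ginibre ensemble and a half-plane. Already there, the conditioned droplet ends in logarithmic cusps, and part of the charge on the wall $\partial U$ is detached from it.
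\end{itemize}
This paper addresses both problems of \cite{C2}.
\begin{itemize}
\item Theorem \ref{thm:hole} proves \eqref{form}, with error $o(\sqrt n)$, for every hole with analytic boundary, wherever it is placed.
\item Theorem \ref{thm:Z} gives the underlying partition function with an error $O(n^{1/2-c})$ in the exponent. It makes no assumption on the free boundary, with or without a wall.
\end{itemize}

\subsection{Potential theoretic background}
We refer to \cite{ST}. Write $\Delta=\partial_x^2+\partial_y^2$ and $\phi_\sigma(z)=\int\log|z-w|^2d\sigma(w)$, and let $K=\C\setminus U$. For $Q$ and $K$ as in Section \ref{sec:main}, the energy $\int(Q-\frac12\phi_\mu)\,d\mu$ has a unique minimizer $\mu_K$ among probability measures on $K$. Let $I_K$ be the minimum. For a suitable constant $F$, the function
\[
u=Q-\phi_{\mu_K}-F
\]
is nonnegative on $K$, and $\mu_K$ is supported in the compact set $S_K=\{z\in K:u(z)=0\}$. Moreover, $Q-u$ is the largest subharmonic function that is at most $Q$ on $K$ and at most $\log|z|^2+O(1)$ at infinity. The unconditioned gas corresponds to $K=\C$.

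\section{Main results}\label{sec:main}

\begin{assumption}\label{ass:U}
$U\ne\C$ is open, $\partial U$ is an embedded real-analytic curve, and $U$ lies locally on one side of it. The curve may be empty, disconnected or unbounded.
\end{assumption}
\begin{assumption}\label{ass:Q}
$Q\in C^4(\C)$, $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$, and $\Delta Q>0$ on $S_K\cup S_\C$.
\end{assumption}

\begin{proposition}\label{prop:structure}
At almost every point of $\partial U$, the derivative of $u$ along the normal pointing into $K$ has a limit $a$ from the side of $K$ and a limit $b$ from the side of $U$. We have
\[
d\mu_K=\frac{\Delta Q}{4\pi}\one_{S_K}\,d^2z+\nu\,|dz|\big|_{\partial U},\qquad \nu=\frac{b-a}{4\pi}\in L^\infty,
\]
and $a\ge0$ wherever $\nu>0$. The set $S_K$ has finite perimeter.
\end{proposition}

Let $\Gamma_+\subset\partial U$ be the set where the trace of $\one_{S_K}$ from $K$ equals $1$. This is the part of the wall wetted by the droplet. Let $\Gamma_-=\{z\in\partial U:a=0<b\}$. With $\Phi$ the standard normal distribution function, put
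\begin{gather*}
\gamma_+=\int_0^\infty\log\Phi(s)\,ds,\qquad
\gamma_-=\int_0^\infty\log\big(\sqrt{2\pi}\,s\,e^{s^2/2}\Phi(-s)\big)\,ds,\\
E_K=\frac1{8\pi}\int_{S_K}\Delta Q\,\log\frac{8\pi^3}{\Delta Q}\,d^2z+\frac1{4\pi}\int_{\partial U}\int_a^b\log\frac{2\pi}t\,dt\,|dz| .
\end{gather*}

\begin{theorem}\label{thm:hole}
Under Assumptions \ref{ass:U} and \ref{ass:Q}, as $n\to\infty$,
\[
\log\mathcal P_n=C_1n^2+C_2n\log n+C_3n+C_4\sqrt n+o(\sqrt n),
\]
where $C_1=I_\C-I_K$, $\;C_2=-\frac12\mu_K(\partial U)$, $\;C_3=E_K-E_\C$, and
\[
C_4=\frac{\gamma_+}{4\pi}\int_{\Gamma_+}\sqrt{\Delta Q}\,|dz|+\frac{\gamma_-}{4\pi}\int_{\Gamma_-}\sqrt{\Delta Q}\,|dz| .
\]
\end{theorem}

Let $Z_n^K$ be the integral that defines $Z_n$, restricted to $K^n$. Then $\mathcal P_n=Z_n^K/Z_n^\C$.

\begin{theorem}\label{thm:Z}
There is an absolute constant $c>0$ such that, under the same assumptions,
\begin{align*}
\log\frac{Z_n^K}{n!}={}&-I_Kn^2-\frac n2\log n+\frac n{4\pi}\int_{S_K}\Big[\frac12\log\frac{8\pi^3}{\Delta Q}+\log\Phi\big(\sqrt{n\Delta Q}\,\dist(z,U)\big)\Big]\Delta Q\,d^2z\\
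&+\frac n{4\pi}\int_{\partial U}\int_a^b\log\Big(2\pi\int_0^\infty e^{-\sqrt n\,ty-\Delta Q\,y^2/2}\,dy\Big)dt\,|dz|+O(n^{1/2-c}).
\end{align*}
For $U=\emptyset$, the term with $\Phi$ and the integral over $\partial U$ are absent.
\end{theorem}

\begin{remark}[Holes in the bulk]
Suppose that $\overline U$ lies in the interior of $S_\C$. Then $\nu$ is the density of the balayage of $\mu_\C|_U$ onto $\partial U$ \cite{C2}, and $a=0<b$ by Hopf's lemma. Hence $C_2=-\frac12\mu_\C(U)$ and
\[
C_3=\int_{\partial U}\nu\,(1-\log2\nu)\,|dz|-\frac12\int_U\log\frac{8\pi^3}{\Delta Q}\,d\mu_\C,\qquad
C_4=\frac{\gamma_++\gamma_-}{4\pi}\int_{\partial U}\sqrt{\Delta Q}\,|dz| .
\]
For $Q=|z|^2$ and a disk of radius $r$, we get $C_3=r^2(1-\log(r\sqrt{2\pi}))$ and $C_4=r(\gamma_++\gamma_-)$, as in \cite{F}.
\end{remark}

\begin{remark}[The half-plane]
Let $Q=|z|^2$ and $K=\{\re z\ge x_0\}$ with $-1<x_0<\sqrt2$. By \cite[Theorem 2.2]{By}, the droplet wets a segment of explicit length $2y_c$, and $\nu$ is positive on a strictly longer segment. On the two remaining intervals $a$ is analytic. It does not vanish identically there, since unique continuation would then give $u=2(\re z-x_0)^2$ near infinity in $K$. Thus $\Gamma_-=\Gamma_+$ up to a null set, and $C_4=(\gamma_++\gamma_-)y_c/\pi$.
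\end{remark}

\subsubsection*{Related works and discussion}
Without a wall, Lebl\'e and Serfaty \cite{LS} found the free energy up to $o(n)$ at every temperature. For $\beta=2$, Byun, Hedenmalm, Wennman and Yoo \cite{BHWY} obtained all orders when $Q$ is analytic and the droplet is connected with smooth boundary. Gases in a Jordan domain with zero potential are treated in \cite{JV}, and the local kernel at a wall in the bulk in \cite{CW}. We do not obtain the $\log n$ and constant terms predicted in \cite{C2}, and we do not treat $\beta\neq2$ or walls with corners.

Our proof uses neither orthogonal polynomials nor a deformation of the droplet. Several of its ingredients are borrowed. The identity behind Proposition \ref{prop:loop} is Quillen's anomaly formula, which was applied to Coulomb gases in \cite{KMMW}. The use of the Feynman--Kac formula for the spin-down Pauli operator comes from Erd\H os \cite{E}; for determinants and Brownian loops see \cite{D}. Lemma \ref{lem:pot} uses Lagrange polynomials in the spirit of Ameur \cite{Am}. Lemma \ref{lem:rho} combines an upper bound with a mass constraint, as in Berman \cite{Be}. The difference quotient arguments of Section \ref{sec:eq} follow \cite{BK,Ca}.

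\subsubsection*{Outline of the rest of the paper}
\begin{itemize}
\item Section \ref{sec:local} writes the free energy as the total mass of a signed measure $\ff$ which depends locally on the weight.
\item Section \ref{sec:prof} computes $\ff$ for weights that depend on one coordinate only.
\item Section \ref{sec:eq} proves Proposition \ref{prop:structure} and further estimates on $u$.
\item Sections \ref{sec:soft} and \ref{sec:wall} show that the weight is nearly one-dimensional along most of the free boundary and most of the wall, and evaluate $\ff$ there.
\item Section \ref{sec:end} concludes the proofs of the two theorems.
\end{itemize}

\section{A local density for the free energy}\label{sec:local}

\subsection{Preliminaries}
Put $\lambda=\log n$, $A=20$, $R_*=n^{5A}$ and $\epsilon_0=n^{-A^2}$. Throughout, $n$ is large and
\[
X\lesssim Y\quad\text{means}\quad|X|\le\lambda^{C}Y\ \text{ for some $C$ independent of $n$.}
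\]
If $B$ is a disk or an interval, $kB$ is its concentric dilate. We identify absolutely continuous measures with their densities, write $\sigma(\chi)=\int\chi\,d\sigma$, and denote by $\Psi^*\sigma$ the pull-back of $\sigma$ under a conformal map $\Psi$. Our partitions of unity are of Whitney type: their disks have bounded overlap, and a function attached to a disk of radius $r$ has gradient $O(1/r)$.

A \emph{background} is a positive measure $\sigma$ of integer mass $N\geq1$ such that $N$, $\max_{\supp\sigma}|z|$ and $\sup_{z,r}\sigma(B(z,r))/r$ are $O(n^A)$. We complete it by a distant unit charge. For $\varrho\in[R_*,2R_*]$, take $N+1$ times the uniform probability measure on $\{|z|=\varrho\}$ and subtract the balayage of $\sigma$ onto that circle. The result is a probability measure, uniform up to a factor $1+O(n^{-3A})$. Let $\omega$ be its average against a fixed smooth bump in $\varrho/R_*$, and let $c_*$ be the same average of $\log\varrho^2$. The function $\bar\phi=\phi_{\sigma+\omega}-c_*$ satisfies $\bar\phi\ge\phi_\sigma-1$, $|\bar\phi(z)-\bar\phi(z')|\le Cn^A|z-z'|^{1/2}$, and
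\[
\bar\phi=\phi_\sigma+O(n^{-3A})\ \text{ for }|z|\le R_*,\qquad \bar\phi=(N+1)\log|z|^2-c_*\ \text{ for }|z|\ge2R_* .
\]
For a polynomial $p\neq0$ of degree less than $N$, write $|p|^2e^{-\bar\phi}=e^{-Y}\sup(|p|^2e^{-\bar\phi})$. The maximum principle and Cauchy's estimate give
\begin{equation}\label{bern}
e^{-Y(z)}\le\min\{1,(2R_*/|z|)^4\},\qquad Y\le Y(z)+C\ \text{ on }B(z,cn^{-2A}e^{-Y(z)/2}).
\end{equation}

A \emph{system} is a pair $(\sigma,m)$, where $\sigma$ is a background and $m$ is a measurable function with $|\log m|=O(\lambda)$. Its gas is the $N$-point process \eqref{gas} with $me^{-\bar\phi}$ in place of $e^{-nQ}$. We denote its one-point density by $\rho=\rho_{\sigma,m}$, and set
\[
D_N(w)=\det\Big(\int z^j\bar z^kw\,d^2z\Big)_{j,k=0}^{N-1},\qquad \F(\sigma,m)=\log D_N(me^{-\bar\phi})+\frac12\int\phi_\sigma\,d\sigma .
\]
For bounded $g$ we have $\partial_s\F(\sigma,me^{sg})=\rho_{\sigma,me^{sg}}(g)$. Convexity and $\log\det(1+T)\le\operatorname{Tr}T$ give
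\begin{equation}\label{second}
0\le\F(\sigma,me^g)-\F(\sigma,m)-\rho(g)\le\rho(g^2)\qquad\text{if }|g|\le1 .
\end{equation}

The weights of interest have the form $m_0e^{-\phi_\sigma}$ with $m_0=e^{-u}\one_K\le1$. In each case below, $\int_{|z|>R_*}m_0\le\epsilon_0$, and $m_0\ge\frac12$ on at least a quarter of any disk of radius at most $n^{-2A}$ centered on $\supp\sigma$. The maximum of $|p|^2e^{-\phi_\sigma}$ is attained on $\supp\sigma$, so it is at most $Cn^{4A}\int|p|^2m_0e^{-\phi_\sigma}$. By \eqref{bern}, passing to the weight $(m_0+\epsilon_0)e^{-\bar\phi}$ therefore multiplies all norms by $1+O(n^{-3A})$. Thus
\begin{equation}\label{floor}
\log D_N(m_0e^{-\phi_\sigma})+\frac12\int\phi_\sigma\,d\sigma=\F(\sigma,m_0+\epsilon_0)+o(1).
\end{equation}

\subsection{The one-point density}

\begin{lemma}\label{lem:pot}
Every system satisfies $\|\phi_\rho-\phi_\sigma\|_\infty\le C\lambda$. Consequently,
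\begin{equation}\label{mass}
|(\rho-\sigma)(\chi)|\le C\lambda\|\Delta\chi\|_1\quad(\chi\in C_c^2),\qquad \rho(B)\le\sigma(2B)+C\lambda ,
\end{equation}
and for backgrounds of equal mass,
\begin{equation}\label{TV}
|\F(\sigma,m)-\F(\sigma',m)|\le C\lambda\,|\sigma-\sigma'|(\C)+1 .
\end{equation}
\end{lemma}
\begin{proof}
Let $z_1,\dots,z_N$ be the gas and $p_j(z)=\prod_{k\ne j}(z-z_k)$. Let $Y_j$ be the function $Y$ of $p_j$. Given the other points, $z_j$ has density at most $n^Ce^{-Y_j}$, by \eqref{bern}. Hence $\E\,e^{Y_j(z_j)/4}\le n^C$, and $Y_*=\lambda+\max_jY_j(z_j)$ has mean $O(\lambda)$. Also $\log^+|z_j|\le CY_*$.

The function $v=\sum_j\log|z-z_j|^2-\phi_\sigma$ vanishes at infinity and attains its maximum $M$ on $\supp\sigma$. Evaluating there gives $\sup|p_j|^2e^{-\bar\phi}\ge e^{M-CY_*}$. By \eqref{bern}, $v\ge M-CY_*+\log|z-z_j|^2$ on a disk of radius $e^{-CY_*}$ about each $z_j$. Outside these disks $v$ is superharmonic on the Riemann sphere. By the minimum principle, for all $z$,
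\[
M\ge v(z)\ge M-CY_*-2\max_j\log^+\frac1{|z-z_j|}.
\]
The last term has mean $O(\lambda)$, because $\rho\le n^C$. So $\E v=\phi_\rho-\phi_\sigma$ has oscillation $O(\lambda)$. This proves the first claim, and \eqref{mass} follows.

Along the segment from $\sigma$ to $\sigma'$, the derivative of $\F$ is $\int(\phi_{\sigma_s}-\phi_{\rho_s})\,d(\sigma'-\sigma)+o(1)$. This gives \eqref{TV}.
\end{proof}

From now on, disks have radius at least $n^{-2}$. When two systems are compared on a disk, that disk and its image lie in $\{|z|=O(n^A)\}$.

\begin{lemma}\label{lem:rho}
Let $(\sigma,m)$ and $(\sigma',m')$ be systems, let $\Psi$ be conformal on $4B$, and let $0\le\delta\le1$. Suppose that on $4B$ the function $\phi_{\sigma'}\circ\Psi-\phi_\sigma$ is within $\delta$ of a harmonic function, and $|\log m'\circ\Psi-\log m|\le\delta$. Then $|\rho-\Psi^*\rho'|(B)\le C\lambda+C\delta\,\sigma(2B)$.
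\end{lemma}
\begin{proof}
Let $\rho_0(z)$ be the supremum of $|F|^2me^{-\bar\phi}(z)$ over holomorphic $F$ on $4B$ with $\int_{4B}|F|^2me^{-\bar\phi}=1$. The densities $\rho,\rho'$ are the analogous suprema over polynomials. So $\rho\le\rho_0$. Using $F=(p\circ\Psi)\Psi'e^H$ with a suitable holomorphic $H$, we also get $\Psi^*\rho'\le e^{C\delta}\rho_0$.

Let $z_B,r$ be the center and radius of $B$. Add to $\sigma$ a uniform measure of mass $k=\lceil C_0\lambda\rceil$ on $\partial(2B)$, and call the new density $\tilde\rho$. Up to a constant and $O(n^{-3A})$, this adds $kG$ to $\bar\phi$, where $G=\log^+(|z-z_B|^2/4r^2)$. Let $\zeta$ be a cutoff in $4B$ which equals $1$ on $3B$. H\"ormander's theorem \cite[Theorem 4.4.2]{H} gives a solution of $\bar\partial v=F\bar\partial\zeta$ with
\[
\int|v|^2e^{-\bar\phi-(k-2)G}(1+|z|^2)^{-2}\le\int|F\bar\partial\zeta|^2e^{-\bar\phi-(k-2)G}.
\]
Thus $\int|v|^2me^{-\bar\phi-kG}\le n^C(2/3)^{2k}$, which is as small a power of $n$ as we wish. The same is true of $|v|^2me^{-\bar\phi}$ on $2B$, since $v$ is holomorphic on $3B$. The function $\zeta F-v$ is a polynomial of degree less than $N+k$. Hence $\rho_0\le(1+Cn^{-3A})\tilde\rho+n^{-3A}$ on $2B$.

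Take a smooth $\chi$ with $\one_B\le\chi\le\one_{2B}$ and $\|\Delta\chi\|_1\le C$. By \eqref{mass}, each of $\rho(\chi)$, $\Psi^*\rho'(\chi)$ and $\tilde\rho(\chi)$ equals $\sigma(\chi)+O(\lambda)$. So the nonnegative measures $e^{C\delta}\rho_0-\rho$ and $e^{C\delta}\rho_0-\Psi^*\rho'$ both give $B$ mass at most $C\lambda+C\delta\sigma(2B)$.
\end{proof}

\subsection{Brownian loops}
Let $\E_z^t$ refer to the planar Brownian bridge $Z$ of duration $t$ from $z$ to $z$. The loop measure is $\int d^2z\int\frac{dt}{2\pi t^2}\,\E_z^t$. As a measure on unrooted, unparametrized loops it is conformally invariant \cite{LW,D}. For subharmonic $\phi$ define, with an It\^o integral,
\[
X=-\int_0^t\partial\phi(Z_s)\,dZ_s,\qquad W=\re(1-e^{-X}).
\]
For smooth $\phi$, It\^o's formula gives $X=\frac14\int_0^t\Delta\phi(Z_s)\,ds-\frac i2\oint(\phi_x\,dy-\phi_y\,dx)$. So $X$ is a conformally invariant function of the unrooted loop. It is unchanged if we add to $\phi$ a function harmonic in a disk containing the loop. Since $\re X\ge0$,
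\begin{equation}\label{lin}
0\le W\le2,\qquad|W-\re X|\le|X|^2,\qquad\E_z^t\re X=\tfrac t4\,(k_t*\Delta\phi)(z),
\end{equation}
where $k_t$ is a probability density of width $\sqrt t$.

Write $dZ_s$ as a Brownian increment plus $\frac{z-Z_s}{t-s}ds$, and note that we may subtract $\partial\phi(z)$ from the integrand. It\^o's isometry and Minkowski's inequality give
\begin{equation}\label{X2}
\int\E_z^t|X|^2d^2z\le Ct\|\nabla\phi\|_2^2,\qquad
\E_z^t|X|^2\le CM^2t^{k+1}\ \text{ if }|\nabla\phi(z+\xi)-\nabla\phi(z)|\le M|\xi|^k .
\end{equation}
The first bound extends the definition of $X$, and the properties above, to $\phi\in H^1_{\rm loc}$. For $\phi=\bar\phi$, integration by parts gives $\|\nabla\bar\phi(\cdot+\xi)-\nabla\bar\phi\|_2^2\le Cn^{2A}|\xi|^{1/2}$. The same argument then yields
\begin{equation}\label{short}
\int\E_z^t|X|^2d^2z\le n^{3A}t^{5/4}.
\end{equation}

Fix a smooth increasing function $\theta$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. The \emph{free energy measure} of a system is
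\begin{equation}\label{deff}
\ff=\Big[\int_0^{R_*^2}\theta(t/\epsilon_0)\,\E_z^tW\,\frac{dt}{2\pi t^2}\Big]d^2z+\big(\tfrac12\log\epsilon_0+c_0\big)\sigma+\log m\int_0^1\rho_{\sigma,m^s}\,ds .
\end{equation}
Here $W$ is formed with $\bar\phi$, and the absolute constant $c_0$ is fixed in Lemma \ref{lem:loc}(ii).

\begin{proposition}\label{prop:loop}
$\F(\sigma,m)=\ff(\C)+c_N+O(1)$, where $c_N$ depends only on $N$ and $n$.
\end{proposition}
\begin{proof}
The last term of \eqref{deff} has total mass $\F(\sigma,m)-\F(\sigma,1)$, so let $m=1$. Take two backgrounds of mass $N$, and let $\phi_0,\phi_1$ be radial mollifications of their functions $\bar\phi$. Then $\dot\phi=\phi_1-\phi_0\in C_c^\infty$. For $\phi=\phi_0+\tau\dot\phi$, define on $L^2(\C)$
\[
\mathcal D=e^{-\phi/2}\bar\partial e^{\phi/2},\qquad H^-=2\mathcal D^*\mathcal D,\qquad H^+=2\mathcal D\mathcal D^*.
\]
The null space of $H^-$ is $\{pe^{-\phi/2}:\deg p<N\}$, and that of $H^+$ is trivial. From $\dot{\mathcal D}=\frac12[\mathcal D,\dot\phi]$ and Duhamel's formula,
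\[
\partial_\tau\operatorname{Tr}(e^{-tH^+_\tau}-e^{-tH^+_0})=t\,\partial_t\operatorname{Tr}\big[\dot\phi\,(e^{-tH^-}-e^{-tH^+})\big].
\]
The operators $H^\pm$ equal a magnetic Laplacian $\pm\frac14\Delta\phi$. So the last trace tends to $\frac1{4\pi}\int\dot\phi\Delta\phi$ as $t\to0$. It tends to $\rho(\dot\phi)$ as $t\to\infty$. By the Feynman--Kac--It\^o formula, $e^{-tH^+}(z,z)=\frac1{2\pi t}\E_z^t(1-W)$. Integrating against $d\tau\,dt/t$, we obtain
\begin{equation}\label{exact}
\Big[\log D_N(e^{-\phi})+\frac1{8\pi}\int\phi\Delta\phi\Big]_{\tau=0}^{\tau=1}=\int_0^\infty\frac{dt}{2\pi t^2}\int\E_z^t(W_1-W_0)\,d^2z .
\end{equation}

The two masses agree. So by \eqref{lin} and \eqref{short}, inserting $\theta(t/\epsilon_0)$ changes \eqref{exact} by $o(1)$.

The range $t\ge R_*^2$ contributes $O(1)$. To see this, rescale so that $R_*=1$. Only loops that meet $B(0,3)$ count, and $|W_1-W_0|\le2\exp(-\int V(Z_s)ds)$ for a fixed bump $V\ge0$ which comes from $\omega$. The loops in $B(0,4)$ of duration at least $1$ have finite measure. The others, viewed on the round sphere, have diameter bounded below. Among these, the loops of spherical duration at most $1$ have finite measure. The rest have finite total weight, because a Schr\"odinger operator on the sphere with a nonzero nonnegative potential has a positive lowest eigenvalue.

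Now remove the mollification, using \eqref{X2}. It remains to note that $\frac1{8\pi}\int\bar\phi\Delta\bar\phi-\frac12\int\phi_\sigma d\sigma$ depends only on $N$ and $n$, up to $o(1)$.
\end{proof}

\subsection{Locality}
Put $\mathsf e(f)=\frac12\log(2\pi^2/f)$.

\begin{lemma}\label{lem:loc}
\begin{itemize}
\item[(i)] $|\ff|(B)\lesssim1+\sigma(2B)$ for every disk $B$. If $\supp\sigma\subset B$, then $|\ff|(\C\setminus2B)\lesssim1$.
\item[(ii)] Suppose that on $B(z,\lambda^2)$ we have $|\log m|\le\epsilon_0$ and $\sigma=f=\Delta V/4\pi\asymp1$, where $|\nabla^3V|^2+|\nabla^4V|\le\delta$ and $n^{-A}\le\delta\le1$. Then the density of $\ff$ satisfies $\ff(z)-f(z)\mathsf e(f(z))\lesssim\delta$.
\item[(iii)] Let $B$ have radius $r$. Let $\Psi$ be conformal on $4B$, with $\frac12\le|\Psi'|\le2$ and $|\Psi''|\,r\,(1+\sigma(4B))^{1/2}\le1$. Suppose that two systems satisfy $\Psi^*\sigma'=\sigma$ and $m'\circ\Psi=m$ on $4B$. Then for $\chi$ supported in $B$ with $|\chi|\le1$ and $|\nabla\chi|\le n^3$,
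\[
(\Psi^*\ff'-\ff)(\chi)-\sigma(\chi\log|\Psi'|)\lesssim1 .
\]
\item[(iv)] If $r\ge1$ and $\sigma,\Psi^*\sigma'$ have densities $O(1)$ on $4B$, then the two equalities in (iii) can be relaxed to $|\Psi^*\sigma'-\sigma|(4B)+\sup_{4B}|\log m'\circ\Psi-\log m|\le r^{-20}$.
\end{itemize}
\end{lemma}
\begin{proof}
A bridge has diameter at most $\lambda\sqrt t$ except with probability $Ce^{-c\lambda^2}$. We ignore the exceptional event.

(i) For the last term of \eqref{deff}, use \eqref{mass}. For the first term, we claim that
\begin{equation}\label{Wbound}
\int_B\E_z^tW\,d^2z\lesssim\min\{r^2,\;t(1+\sigma(2B))\},\qquad t\ge\epsilon_0/4,
\end{equation}
where $r$ is the radius of $B$. This is trivial if $\lambda\sqrt t\ge r/10$. Otherwise cover $B$ by disks $D$ of radius $\lambda\sqrt t$. For loops rooted in $D$, we may replace $\bar\phi$ by $\phi_\tau$, where $\tau=(\sigma+\omega)|_{2D}$. If the mass $|\tau|$ is at least $1$, use $W\le2$. If it is smaller, the bound $\tau(B(z,s))\le Cn^As$ gives $\int_{2D}|\nabla\phi_\tau|^2\lesssim|\tau|$, and we use \eqref{lin} and \eqref{X2}. In both cases $D$ contributes $\lesssim t|\tau|$, which proves \eqref{Wbound}.

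The first assertion follows. For the second, cover $B(0,4R_*)\setminus2B$ by $O(\lambda)$ Whitney disks. The loops rooted further out contribute $O(1)$, since $X\in2\pi i\mathbb Z$ for loops that avoid $B(0,2R_*)$.

(ii) The last term of \eqref{deff} is negligible, since $\rho(z)\le Cn^{4A}$. For $t>\lambda^2$ the loop spends time $\lambda^2/2$ in the disk with probability $1-O(e^{-c\lambda^2})$, so $\E_z^te^{-X}=O(e^{-c\lambda^2})$.

For $t\le\lambda^2$, expand $V$ at $z$ and write $X=X_2+X_3+X_4$ according to the quadratic term, the cubic term and the remainder. Rotation by $\pi$ preserves $X_2$ and reverses $X_3$. So \eqref{X2} gives $\E_z^t(e^{-X}-e^{-X_2})\lesssim\delta t^2$. By L\'evy's area formula, $\E_z^te^{-X_2}=2\pi ft/(e^{2\pi ft}-1)$ with $f=f(z)$. The $t$-integral in \eqref{deff} is therefore $-\frac f2\log(f\epsilon_0)+c'f$, up to an error $\lesssim\delta$, with $c'$ absolute. Choose $c_0=\frac12\log(2\pi^2)-c'$.

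(iii) For the last term of \eqref{deff}, use Lemma \ref{lem:rho}. Loops rooted in $B$ that leave $2B$ have measure $O(1)$, and likewise in the image. For the other loops, replace $\chi(z)$ by the time average of $\chi$ along the loop, and use conformal invariance. The two expressions then differ only in that time is measured by $ds$ in one and by $|\Psi'(Z_s)|^2ds$ in the other.

This changes the time average by $\lesssim\|\Psi''\|_\infty\sqrt t$. By \eqref{Wbound}, the total effect is $\lesssim\|\Psi''\|_\infty r(1+\sigma(4B))^{1/2}\le1$. It also changes the cutoff $\theta$, for $t\asymp\epsilon_0$ only. By \eqref{lin} and \eqref{short}, the effect of this is
\[
\int\chi\,d\sigma\int_0^\infty\big[\theta(|\Psi'|^2t/\epsilon_0)-\theta(t/\epsilon_0)\big]\frac{dt}{2t}+o(1)=\sigma(\chi\log|\Psi'|)+o(1).
\]

(iv) The potential of $(\Psi^*\sigma'-\sigma)|_{4B}$ has gradient $O(r^{-10})$. So Lemma \ref{lem:rho} still applies, and $\E_z^t|X-X'|\le Cr^{-10}\sqrt t$ for loops in $2B$. This handles $t\ge r^{-2}$. For smaller $t$, use \eqref{lin}. The linear terms contribute $\lesssim r^{-20}$. The quadratic terms are $\lesssim t^2$ by \eqref{X2}, since the potential of a bounded density has a log-Lipschitz gradient. They contribute $\lesssim1$.
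\end{proof}

The Ginibre weight $e^{-|z|^2}$ has $\sigma=\frac1\pi\one_{|z|\le\sqrt N}$ and $D_N=\prod_{k<N}\pi k!$. By \eqref{floor} and Stirling's formula, its system satisfies
\begin{equation}\label{gin}
\F=N\mathsf e(1/\pi)+O(\lambda).
\end{equation}
Parts (i) and (ii) give $\ff(\C)-N\mathsf e(1/\pi)\lesssim\sqrt N$. Hence
\begin{equation}\label{cN}
c_N\lesssim\sqrt N .
\end{equation}

\section{One-dimensional profiles}\label{sec:prof}

A continuous function $u$ is a \emph{solution}, with density $f$ and measure $\sigma\geq0$, if
\[
\Delta u=4\pi(f-\sigma),\qquad u\ge0\text{ on }K,\qquad\supp\sigma\subset S:=K\cap\{u=0\}.
\]
If $a,b$ are its one-sided normal derivatives on the wall, its \emph{predicted free energy measure} is
\begin{equation}\label{defp}
\fp=\Big[\mathsf e(f)+\log\Phi\big(\sqrt{4\pi f}\,\dist(z,U)\big)\Big]f\one_S\,d^2z+\Big[\frac1{4\pi}\int_a^b\Lambda(t,f)\,dt\Big]|dz|\big|_{\partial U},
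\end{equation}
where $\Lambda(t,f)=\log\big(2\pi\int_0^\infty e^{-|t|y-2\pi fy^2}dy\big)$. For $f\asymp1$ and $|t|\le n$,
\begin{equation}\label{Lam}
|\Lambda|\le C\lambda,\qquad|\partial_t\Lambda|\le C(1+|t|)^{-1},\qquad|\partial_f\Lambda|\le C(1+|t|)^{-2}.
\end{equation}

Let $K=\{y\ge0\}$ and $\eta^\sharp=\max(\eta,0)$. We also allow the \emph{free} case $K=\C$ and $\eta^\sharp=\eta$. Take a constant $f\asymp1$ and numbers $\eta_\pm=O(\sqrt n)$ with $\eta_+-\eta_-\ge c/n$ and $|\eta_\pm^\sharp|\le n^{1/4}$. The corresponding \emph{profile} is
\[
v(y)=2\pi f\min_{\eta_-\le\eta\le\eta_+}\big(y^2-2\eta y+(\eta^\sharp)^2\big).
\]
It is a solution. Its measure is $dx$ times the image of $f\,d\eta|_{[\eta_-,\eta_+]}$ under $\eta\mapsto\eta^\sharp$. Conversely, a solution of constant density which depends only on $y$ is convex in $K$, so its zeros there form an interval. If its measure is nonzero, it is therefore given by this formula.

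Choose $T\in[n^{10},2n^{10}]$ so that $N=Tf(\eta_+-\eta_-)$ is an integer. Put $\varrho=T/2\pi$ and $\Pi(z)=\varrho e^{-iz/\varrho}$. Transporting one period of the measure and of $e^{-v}\one_K+\epsilon_0$ by $\Pi$, we obtain a rotation-invariant system. For its free energy measure $\ff$, we can write $\Pi^*\ff-\fp=dx\otimes\fg(dy)$.

\begin{lemma}\label{lem:prof}
If $|\chi|\le1$ and $|\chi'|\le C/s$ on $\R$, with $1\le s\le n$, then $\fg(\chi)\lesssim1/s$.
\end{lemma}
\begin{proof}
We first compute $\fg(\R)$. The potential of the system at $\Pi(z)$ is $2N\log\varrho+\varphi(y)$, where
\[
\varphi(y)=4\pi f\int_{\eta_-}^{\eta_+}\max(y,\eta^\sharp)\,d\eta,\qquad v+\varphi=2\pi f\big(y^2-2\eta_-y+(\eta_+^\sharp)^2\big).
\]
We use \eqref{floor}. The monomials are orthogonal, and with $\eta_k=\eta_-+(k+1)/(Tf)$,
\[
\|z^k\|^2=T\varrho^{2k-2N}\int\one_K\,e^{-2\pi f(y^2-2\eta_ky+(\eta_+^\sharp)^2)}dy .
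\]
The energy term of $\F$ equals $N^2\log\varrho+2\pi Tf^2\int_{\eta_-}^{\eta_+}((\eta_+^\sharp)^2-(\eta^\sharp)^2)\,d\eta$. Replacing the sum over $k$ by an integral, we get
\[
\frac\F T=f\int_{\eta_-}^{\eta_+}\log\Big(2\pi\int\one_K\,e^{-2\pi f(y^2-2\eta y+(\eta^\sharp)^2)}dy\Big)d\eta+O(1/n).
\]
The main term is the mass of $\fp$ per unit length; substitute $t=-4\pi f\eta$ on the wall. By Proposition \ref{prop:loop} and \eqref{cN}, $\fg(\R)=O(1/n)$.

Let $e_\pm=\eta_\pm^\sharp$ and $d=e_+-e_-$. By Lemma \ref{lem:loc}(i) and (ii), $|\fg|(\R)\lesssim\sqrt n$, and the points at distance at least $t$ from $\{e_-,e_+\}$ have $|\fg|$-measure $\lesssim1/t$, for $1/n\le t\le n$. This proves the lemma when $\chi(e_-)=\chi(e_+)$. If $d\le1$, the same tail bound holds for the distance to $e_-$ alone, and we are done.

If $d>1$, let $\chi_\pm$ be tent functions of height $1$ and half-width $d/20$ centered at $e_\pm$. It suffices to show that $\fg(\chi_+)\lesssim1/d$. Apply Lemma \ref{lem:loc}(iii) on disks of radius $d/10$. It shows that, with an error $\lesssim1/d$, we may replace the profile by the free one with the same $e_\pm$. For the free profile, applied to a rotation by $\pi$, it gives $\fg(\chi_+)-\fg(\chi_-)\lesssim1/d$. We have already shown that $\fg(\chi_++\chi_-)\lesssim1/d$.
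\end{proof}

\section{The equilibrium measure}\label{sec:eq}

For two solutions with the same $K$, Kato's inequality \cite{BP} gives
\begin{equation}\label{kato}
\Delta|u-u'|\ge4\pi\big(|\sigma-\sigma'|-|f-f'|\big).
\end{equation}
Indeed, $\sigma$ vanishes on $\{u>u'\}$ and $\sigma'$ vanishes on $\{u<u'\}$.

Near the wall we use the conformal coordinate $x+iy$ obtained by complexifying arclength. Then $K=\{y\ge0\}$, and the chart has derivative of modulus $1$ on the wall. Conformal maps take solutions to solutions. We need only a collar of the compact part of the wall near $S_K$.

\subsection{Proof of Proposition \ref{prop:structure}}
Let $\check Q=Q-u$. Comparison with the solution of a Dirichlet problem in a one-sided collar of the wall gives $\check Q\le Q+C\dist(\cdot,K)$. Hence $\check Q(\cdot+\xi)-C'|\xi|\le Q$ on $K$ for small $\xi$. By the maximality of $\check Q$, $u$ is locally Lipschitz. So $\mu_K|_{\partial U}$ has a bounded density $\nu$.

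In the interior of $K$, $u$ solves the classical obstacle problem. Thus it is $C^{1,1}$ there and $\mu_K=\frac{\Delta Q}{4\pi}\one_{S_K}$ \cite{Ca,Fr}. In the collar, $u$ is locally a $C^4$ function minus the potentials of the two parts of $\mu_K$, smoothly cut off. Therefore
\begin{equation}\label{uy}
u_y=G-2\pi\operatorname{sgn}(y)\,P_{|y|}*\nu ,
\end{equation}
where $P$ is the Poisson kernel and $G$ is log-Lipschitz. This gives $a=G-2\pi\nu$ and $b=G+2\pi\nu$. Where $\nu>0$ we have $u=0$, and so $a\geq0$.

Apply \eqref{kato} to $u$ and its horizontal translate $u(\cdot+s)$. The quotient $|u(\cdot+s)-u|/s$ is bounded, and its Laplacian is at least $4\pi|\mu_K(\cdot+s)-\mu_K|/s-C$. Hence $\partial_x\mu_K$ is a finite measure, and $u_x\in H^1$ by Caccioppoli's inequality. Next, consider the negative part
\begin{equation}\label{ws}
w_s=s^{-2}\big(u(\cdot+s)+u(\cdot-s)-2u\big)_- .
\end{equation}
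It vanishes on $S_K$, so $\Delta w_s\ge-C$. It is bounded in $L^2$, hence locally bounded. Thus $u_{xx}\ge-C$, and $\int|u_{xx}|\,dx\le C$ on every horizontal line.

For $y>0$, vertical translations give $\Delta|u_y|\ge4\pi|\partial_y\mu_K|-C$. Test this against a cutoff which rises linearly on $\delta<y<2\delta$. Since $|u_{yy}|\le|u_{xx}|+C$ there, we get locally
\[
|\partial_y\mu_K|(\{y>2\delta\})\le C+\frac C\delta\int_{\delta<y<2\delta}|u_{yy}|\le C .
\]
Away from the wall, all translations are allowed. So $S_K$ has finite perimeter.\qed

\subsection{Estimates on the microscopic scale}
From now on we magnify the plane by $\sqrt n$ and keep the letters $U,K,u,a,b,\nu,G$. Thus $u$ stands for $nu(\cdot/\sqrt n)$. It is a solution whose measure $\sigma$ has mass $n$. Within distance $c\sqrt n$ of $S$, its density satisfies $f\asymp1$, $|\nabla f|\le Cn^{-1/2}$ and $|\nabla^2f|\le C/n$. Let $m=e^{-u}\one_K+\epsilon_0$, and let $\ff$ and $\fp$ refer to these data. Since $I_K=F+\frac12\int\phi_{\mu_K}d\mu_K$, scaling and \eqref{floor} give
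\begin{equation}\label{ZF}
\log(Z_n^K/n!)=-I_Kn^2-\tfrac n2\log n+\F(\sigma,m)+o(1).
\end{equation}
In the collar, the estimates above become
\begin{equation}\label{scaled}
|\nabla u|+\nu+\int|\partial_x\sigma|+\int|u_{xx}(x,y)|\,dx\le C\sqrt n,\qquad G(z)-G(z')\lesssim|z-z'|+n^{-5}.
\end{equation}
In particular the variation of $\nu$ satisfies $\int|d\nu|\le C\sqrt n$.

Call $B$ an \emph{edge disk} if its radius $r$ is at most $c\sqrt n$, $4B\subset K$, and $2B$ meets $\partial S$. We use three classical facts about the obstacle problem with a positive Lipschitz right-hand side \cite{Ca,Fr}. First, $|\nabla^2u|\le C$ on $3B$. Second, $\sup_{B(z,t)}u\ge ct^2$ for $z\in\partial S\cap2B$ and $t\le r$. Third, $\partial S\cap2B$ is covered by $O(r/t)$ disks of radius $t$.

\begin{lemma}\label{lem:convex}
Let $B_i$ be disks of a common radius $R\in[1,n^{1/4}]$, with bounded overlap and $\sigma(B_i)\ge1$. If they are centered on the wall, then $\sum_i\|(u_{xx})_-\|_{L^\infty(2B_i)}^2\le C\lambda$. If all the $4B_i$ lie in $\frac52B$ for an edge disk $B$, the same holds with $u_{xx}$ replaced by the least eigenvalue of $\nabla^2u$.
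\end{lemma}
\begin{proof}
Take $w_s$ as in \eqref{ws}. In the second case, take its supremum over all directions. Then $0\le w_s\le C$ and $\Delta w_s\ge-C/n$, so $\int|\nabla w_s|^2\le C$ by Caccioppoli's inequality.

The probability measure $\tau=\sigma|_{B_i}/\sigma(B_i)$ satisfies $\tau(B(z,t))\le C\sqrt n\,t$, so its logarithmic energy is $O(\lambda)$. Since $\tau(w_s)=0$, the mean of $w_s$ over $3B_i$ is at most $C\sqrt\lambda\,\|\nabla w_s\|_{L^2(3B_i)}$. By subharmonicity, so is $\sup_{2B_i}w_s$, up to $CR^2/n$. Square, sum over $i$, and let $s\to0$.
\end{proof}

\begin{lemma}\label{lem:comp}
Let $u,u'$ be solutions bounded by $n^C$ on $\{|x|\le5l,\ |y|\le h\}$, where $l\ge\lambda^2h$. Let $\varepsilon\ge1/n$. Suppose that $|u-u'|\le\varepsilon$ for $|y|=h$, and that $|f-f'|\le\varepsilon/h^2$. Then $|u-u'|\le C\varepsilon$ for $|x|\le4l$, and $|\sigma-\sigma'|(\{|x|\le3l,\ |y|\le h/2\})\le C\varepsilon l/h$.
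\end{lemma}
\begin{proof}
The short sides have harmonic measure $O(e^{-cl/h})$ from $|x|\le4l$. So \eqref{kato} and the maximum principle give the first bound. Testing \eqref{kato} against a cutoff gives the second.
\end{proof}

\section{The free boundary}\label{sec:soft}

Put $L=n^{1/20000}$.

\begin{proposition}\label{prop:soft}
Let $B$ have radius $r\in[L/100,c\sqrt n]$, with $4B\cap\partial U=\emptyset$. If $\chi$ is supported in $B$, $|\chi|\le1$ and $|\nabla\chi|\le C/r$, then $(\ff-\fp)(\chi)\lesssim r^{1-1/1000}$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:loc}(i) and (ii), we may assume that $B$ is an edge disk. Put $s=r^{1/1000}$, $l=s^{30}$ and $R=s^{100}$. Split $\chi$ by a partition of unity into disks $D$ of radius $\max\{s,\dist(\cdot,\partial S)/10\}$. There are $O(r/s)$ of them.

The disks centered at distance more than $10s$ from $\partial S$ contribute $\lesssim r/s+r^2/n$ in total, by (i) and (ii). Any other disk has radius $s$. It contributes $\lesssim s^2$, and only $\lesssim1$ if $\sigma(4D)\le1$. We show that all but $\lesssim rs^{-40}$ of the remaining disks also contribute $\lesssim1$, which suffices.

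Take $O(r/R)$ disks $B_i$ of radius $R$, such that each remaining $D$ has $100D\subset B_i$ for some $i$. By Lemma \ref{lem:convex}, $\nabla^2u\ge-R^{-2}$ on $2B_i$ for all but $C\lambda R^4$ indices. The exceptional $B_i$ contain $\lesssim R^6$ disks $D$. For another $B_i$, with center $z_i$, the set
\[
\mathcal K=\{z\in\overline{2B_i}:u(z)+R^{-2}|z-z_i|^2\le4\}
\]
is convex and contains $S\cap2B_i$. By quadratic growth, $\partial S\cap B_i$ lies within distance $O(1)$ of $\partial\mathcal K$.

The curve $\partial\mathcal K$ has total curvature $2\pi$. So, outside $O(l)$ arcs of length $l$, its tangent turns by at most $1/l$ within arclength $l$ of any given point. This excludes $O(l^2)$ disks $D$ for each $i$, and $O(rs^{-40})$ in all.

Each disk $D$ that is left has its center within $11s$ of the midpoint of a chord of $\mathcal K$ of length at least $l$. Take this chord as the $x$-axis and its midpoint as the origin. On the chord $0\le u\le4$, so $0\le u\le Cs^2$ for $|y|\le50s$. Almost convexity then gives $|u_x|\le Cs^2/l$ for $|x|\le s^2$, $|y|\le50s$.

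Let $v(y)$ be the solution of density $f(0)$ with boundary values $u(0,\pm50s)$. By Lemma \ref{lem:comp}, on $4D$ the functions $u,v$ differ by $O(s^{-26})$, and their measures differ by $O(s^{-25})$. Since $\sigma(4D)>1$, $v$ extends to a free profile. Now apply Lemma \ref{lem:loc}(iv) with $\Psi=\Pi$, and then Lemma \ref{lem:prof} on each vertical line. This shows that $D$ contributes $\lesssim1$.
\end{proof}

\section{The wall}\label{sec:wall}

Let $\chi_0(y)$ equal $1$ for $|y|\le L$, vanish for $|y|\ge2L$, and be linear in between. If the collar has ends, we cut $\chi_0$ off there. They are at distance $c\sqrt n$ from $S$, where $\fp=0$ and $|\ff|$ has mass $\lesssim1$. We work in the collar coordinates, which changes $\fp(\chi_0)$ by $O(L^2)$.

\begin{proposition}\label{prop:wall}
$(\ff-\fp)(\chi_0)\lesssim\sqrt n/L$.
\end{proposition}

The wall carries up to $C\sqrt n$ particles per unit length, so closeness to a profile is not enough here. We shall modify the system so that it is exactly a conformal image of a profile on each of many cells.

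\subsection{Good arcs}
Put $h=10L$, $\ell=L^3$, $M=L^{100}$ and $\varepsilon=L^{-200}$. Divide the wall into arcs $J$ of length between $\ell$ and $2\ell$. When we discuss an arc, we take its midpoint as the origin. Call $J$ \emph{empty} if $\sigma(3J\times[-\frac h2,\frac h2])\le1$.

\begin{lemma}\label{lem:good}
Apart from \emph{bad} arcs of total length $\lesssim\sqrt nL^{-5}$, every nonempty arc is \emph{good} in the following sense. We have $\int_{5J}|d\nu|\le L^9$. There are a profile $v$ of density $f(0)$ and numbers $\alpha,\alpha'=O(L^9)$ such that
\[
u^*(x,y)=v(y)+\alpha x\max(y,0)+\alpha'x\min(y,0)
\]
is a solution on $5J\times[-h,h]$, and with $\sigma^*$ its measure,
\begin{equation}\label{close}
|u-u^*|\le C\varepsilon\ \text{ on }4J\times[-h,h],\qquad|\sigma-\sigma^*|(3J\times[-\tfrac h2,\tfrac h2])\le CL^2\varepsilon .
\end{equation}
Write $a_J=v'(0+)$ and $b_J=v'(0-)=a_J+4\pi\nu_J$. Then $\alpha=0$ unless $a_J\ge M$, and $\alpha'=\alpha$ unless $4\pi\nu_J\ge M$.
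\end{lemma}
\begin{proof}
Let $g_\pm=u(\cdot,\pm h)$ and $k(x)=\sup_{|y|\le h}|u_x(x,y)-u_x(x,0)|$. Up to a function with bounded gradient, $-u_x$ is locally the potential of $\partial_x\sigma$. Thus
\[
k(x)\le Ch+C\int\log\Big(1+\frac h{|x-x'|}\Big)\,|\partial_x\sigma|(dx'dy'),
\]
and $\int k\lesssim L\sqrt n$. Declare $J$ bad if the integral over $5J$ of $|d\nu|+k+|u_{xx}(\cdot,0)|+|g_+''|+|g_-''|$ exceeds $L^9$. By \eqref{scaled}, these arcs have total length $\lesssim\sqrt nL^{-5}$.

On any other nonempty arc, $u(\cdot,y_0)\ge0$ has a zero in $3J$ for some $y_0\in[0,h/2]$. On $5J$, both $u(\cdot,0)-u(\cdot,y_0)$ and $u_x(\cdot,0)$ oscillate by at most $L^9$. It follows that $|u_x(\cdot,0)|\le CL^9$, and then that $|g_\pm'|\le CL^9$, on $5J$.

Next, group the arcs into intervals of length about $R=L^{1000}$. By Lemma \ref{lem:convex}, we have $u_{xx}\ge-R^{-2}$ around all but $C\lambda R^4$ of the intervals that contain a nonempty arc. Declare the arcs in the exceptional intervals bad; their length is $\lesssim n^{1/4}$. On the other intervals, each $g\in\{g_+,g_-,g_++g_-\}$ becomes convex when we add $(x-x_0)^2/R^2$, where $x_0$ is the center of the interval. A convex function $\tilde g$ satisfies
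\[
\int_{\{|\tilde g'|\le H\}}\tilde g''\le2H,\qquad\int_{\{|\tilde g|\le H\}}|\tilde g'|\le4H .
\]
Take $H=L^{110}$, and declare $O(L^{313})$ further arcs bad in each interval. On the remaining arcs $\int_{5J}|g''|\le\varepsilon/\ell$, and moreover $\int_{5J}|g'|\le\varepsilon$ whenever $|g(0)|\le2Mh$. Hence on $5J$,
\[
g_+(x)=g_+(0)+\alpha hx+O(\varepsilon),\qquad g_-(x)=g_-(0)-\alpha'hx+O(\varepsilon).
\]
We can take $\alpha=0$ if $g_+(0)\le2Mh$, and $\alpha'=\alpha$ if $|g_+(0)+g_-(0)|\le2Mh$.

The case $g_+(0)+g_-(0)>2Mh$ does not occur. Indeed $\Delta u\le C$, so over $3J$ the function $u$ is at least the linear interpolation in $y$ of these two affine functions, minus $Ch^2$. As $g_+\ge0$, $u$ would be positive on $3J\times[0,h/2]$, and $J$ would be empty.

Let $v(y)$ be the solution of density $f(0)$ with $v(\pm h)=g_\pm(0)$. If $\alpha\ne0$, then $v(h)>2Mh$, which forces $v(y)\ge My$ on $[0,h]$. If $\alpha'\ne\alpha$, then
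\[
-2Mh>v(h)+v(-h)-2v(0)=-4\pi h\nu_J+O(h^2),
\]
so $4\pi\nu_J\ge M$. In all cases, therefore, $u^*$ is a solution. Its density on the wall is $\nu_J+(\alpha'-\alpha)x/4\pi$. Lemma \ref{lem:comp} gives \eqref{close}. As $J$ is nonempty, $v$ extends to a profile. In particular $v(0)=0$ and $a_J\ge M$ if $\alpha\neq0$.
\end{proof}

\subsection{A modified system}
The \emph{cell} over an arc $J$ is $C_J=\{x\in J,\ |y|<\min(3L,\dist(x,\partial J))\}$. We define $(\sigma',m')$ by the following changes.
\begin{itemize}
\item For a good arc, let $\kappa=(\alpha'-\alpha)/(4\pi\nu_J)$, with $\kappa=0$ if $\alpha'=\alpha$. Let $\Psi_J(z)=z+\kappa z^2/2$. On $C_J$, use the pull-backs under $\Psi_J$ of the measure of $v$ and of $e^{-v}\one_K+\epsilon_0$. The new density on the wall is exactly that of $\sigma^*$. Since $\kappa=O(L^9/M)$, we have $|\sigma-\sigma'|(C_J)\le L^{-70}$.
\item Divide the bad arcs into \emph{small} arcs $J$ of length about $\delta=1/L$. If $\nu\ge1/n$ almost everywhere on $J$, use on $C_J$ the profile with no area part that has the values of $a,b,f$ at one typical point of $J$. Put $\Psi_J(z)=z$. Otherwise delete the charge on $J$, and assign no cell to $J$.
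\end{itemize}
By \eqref{scaled}, $|\sigma-\sigma'|(\C)\le C\sqrt n/L$.

To make the total masses equal and integer, add to both measures suitable uniform charges of size $O(\sqrt n/L)$ on a unit disk at distance $C\sqrt n$, with $C$ large. By Lemma \ref{lem:loc}(iii) on one large disk, this changes $\ff(\chi_0)$ by $\lesssim1$. We keep the same notation.

\begin{lemma}\label{lem:mod}
$(\ff-\ff')(\chi_0)\lesssim\sqrt n/L$.
\end{lemma}
\begin{proof}
We first show that $\F(\sigma,m)-\F(\sigma',m')\lesssim\sqrt n/L$. By \eqref{TV}, we may replace $\sigma$ by $\sigma'$. Let $\rho$ be the density of any system with background $\sigma'$. By \eqref{mass}, it gives mass $\lesssim1+y^2$ to a disk of radius $y/4$ at height $y\ge4n^{-2}$. The strip $0<y<4n^{-2}$ is negligible in the integrals below that carry a factor $y$. On a good cell we get
\begin{equation}\label{rhocell}
\int_{C_J\cap K}y\,d\rho\lesssim L^5,\qquad\rho(C_J)\lesssim\ell(M+\nu_J).
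\end{equation}
On $K$ we have $\log m=\mathsf h(u)$, where $\mathsf h(t)=\log(e^{-t}+\epsilon_0)$ and $|\mathsf h'|,|\mathsf h''|\le1$. Off $K$, $m=m'$. We change $m$ in three steps. In the first two, interpolation shows that changing $\log m$ by $g$ costs at most $\sup_\rho\rho(|g|)$.

\emph{Small cells.} Here $u=0$ on $J$. Put $\mathsf V(x,y)=\int\frac y{y+|x-x'|}|d\nu|(x')$. Then $|P_y*\nu-\nu|\le C\mathsf V$ and $\int\mathsf V\,dx\lesssim y\sqrt n$. By \eqref{uy} and \eqref{scaled},
\[
u-v\lesssim y\Big(\delta+\int_J|d\nu|+\mathsf V\Big)\qquad\text{on }C_J\cap K.
\]
The function $\mathsf V$ varies by a bounded factor on each of the disks above. Summing over these disks, the total cost is $\lesssim\delta\sqrt n$.

\emph{Good cells, from $u$ to $u^*$.} If $\nu_J\le M$, the cost is $\lesssim\varepsilon\ell M\le1$. Otherwise $\nu>0$ on $5J$, so $u=u^*=0$ there. Then \eqref{kato}, \eqref{close} and a barrier give $|u-u^*|\le C\varepsilon y$ on $C_J\cap K$, and the cost is $\lesssim\varepsilon L^5$.

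\emph{Good cells, from $u^*$ to the pulled-back profile.} Write $\Psi_J=\xi+i\upsilon$, so that $\upsilon=y(1+\kappa x)$. The change is $g=\mathsf h(u^*)-\mathsf h(v(\upsilon))$ on $C_J\cap K$. It vanishes if $\alpha=\kappa=0$. Otherwise $v(0)=0$, and
\[
u^*-v(\upsilon)=\xi\upsilon\,(\alpha-\kappa v'(\upsilon))+O(|\kappa|\ell\,\mathsf d),\qquad\mathsf d=\ell\upsilon\big(|\alpha|+|\kappa|(a_J+L)\big)\le L^{-80}(1+v(\upsilon)).
\]
Where $v(\upsilon)\ge\lambda^2$, $g$ is smaller than any power of $n$. Elsewhere $a_J\upsilon\le\lambda^2$, so
\[
\mathsf d\le\bar g:=L^{15}\Big(\min(\upsilon,1/M)+\frac1{M+\nu_J}\Big)\le2L^{-85}.
\]
Hence $g=\xi\,q(\upsilon)+O(L^{-80}\bar g)$ for a function $q$ with $\ell|q|\le C\bar g$. By \eqref{rhocell}, $\int_{C_J\cap K}\bar g\,d\rho\lesssim L^{20}$. The same bound holds for the density of the system of the profile, pulled back by $\Pi\circ\Psi_J$.

Apply \eqref{second} at $(\sigma',m')$, to all good cells at once. The quadratic term is $\lesssim L^{-65}$ per cell. In the linear term we may replace $\rho'$ by the density of the profile. Indeed, the two differ in $L^1(C_J)$ by $\lesssim L^4$, by Lemma \ref{lem:rho} on Whitney disks along $J$ and by \eqref{mass} elsewhere. The density of the profile depends on $\upsilon$ only. The horizontal sections of $\Psi_J(C_J)$ are symmetric about $\xi=0$ up to $O(|\kappa|\ell^2)$. So the odd term $\xi q(\upsilon)$ cancels, and the linear term is $\lesssim L^{-60}$ per cell. This proves the bound on $\F$.

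By Proposition \ref{prop:loop}, it remains to bound $(\ff-\ff')(1-\chi_0)$. The region at distance $c\sqrt n$ from $S$ contributes $\lesssim\sqrt n/L$, by Lemma \ref{lem:loc}(i). Cover the rest by $O(\sqrt n/L)$ Whitney disks $B$ relative to the wall, of radius at least $L/20$. If $4B$ meets a cell, then $B$ has radius $O(L)$ and the cell is good, so the two systems are $O(L^{-70})$-close on $4B$. By Lemma \ref{lem:loc}(iii) and (iv), each disk contributes $\lesssim1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:wall}}
By Lemma \ref{lem:mod}, we need only evaluate $\ff'(\chi_0)$. Let $d(z)$ be the distance from $z$ to the endpoints of the arcs that carry cells. Use a partition of unity into disks $B$ of radius $\max\{1/n,\min(L,d)/100\}$. There are $O(\sqrt n/\ell)$ cells, so there are $\lesssim\sqrt n/L$ disks.

Call $B$ \emph{inner} if $4B$ lies in a cell. The double of any other disk meets the arc of a cell only if the radius is $1/n$. So these doubles have $\sigma'$-mass $\lesssim L^2$ per good arc, $\lesssim L\ell$ per bad arc and $\lesssim1$ per empty arc. By Lemma \ref{lem:loc}(i), the disks that are not inner contribute $\lesssim\sqrt n/L$.

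On the inner disks of $C_J$, apply Lemma \ref{lem:loc}(iii), taking for $\Psi$ the collar chart followed by $\Pi\circ\Psi_J$. Its hypothesis holds, because $|\Psi''|\le C(n^{-1/2}+|\kappa|)$ and $\sigma'(4B)\le CL(L+\nu_J)$. The terms with $\log|\Psi'|$ add up to $O(1)$ per cell. For the area part this is clear. On the wall they give
\[
\int_J\nu_J(1+\kappa x)\log(1+\kappa x)\,dx+o(1)=O(\nu_J\kappa^2\ell^3)+o(1).
\]

In the system of the profile, we now enlarge the region covered by the inner disks to the full strip over $\Psi_J(J)$, still weighted by $\chi_0\circ\Psi_J^{-1}$. By Lemma \ref{lem:loc}(i), this costs $\lesssim L^2$ for a good cell and $\lesssim1$ for a small one. Then Lemma \ref{lem:prof}, on each vertical line, replaces the free energy measure by the predicted measure $\fp_J$ of the profile. The error is $\lesssim|J|/L$. Note that $\Psi_J(J)$ has the same length as $J$.

It remains to compare the measures $\fp_J$ with $\fp$.
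\begin{itemize}
\item The area parts differ by $\lesssim L^2$ over a good arc, by \eqref{close}, and by $\lesssim L\ell$ over a bad arc.
\item The empty arcs and the deleted charges contribute $\lesssim\sqrt n/L$, since $|\fp|\le C\lambda\sigma$.
\item On a small arc with a cell, the wall parts differ by $\lesssim\delta(\delta+\int_J|d\nu|)$, by \eqref{Lam} and \eqref{scaled}.
\item On a good arc, apply \eqref{uy} to $u-u^*$. By \eqref{close}, the corresponding function $G$ is $O(L\sqrt\varepsilon)$ on $J$. So $a=a_J+\alpha x$ and $b=b_J+\alpha'x$, up to $O(L^{-90})$ in $L^1(J)$. Expand $\int_a^b\Lambda(t,f)\,dt$ using \eqref{Lam}. The terms linear in $x$ integrate to zero. The quadratic terms give $O(L^{18}\ell^3/M)$, because $\alpha\neq0$ implies $a_J\ge M$ and $\alpha'\ne0$ implies $b_J\ge M$. Freezing $f$ costs $O(\ell^2/\sqrt n)$.
\end{itemize}
All these errors add up to $\lesssim\sqrt n/L$.\qed

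\section{Proofs of Theorems \ref{thm:hole} and \ref{thm:Z}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:Z}]
The region at distance $c\sqrt n$ from $S$ has $|\ff|$-measure $\lesssim1$. In the rest of the plane, split $1-\chi_0$ along Whitney disks relative to the wall, of radius at most $c\sqrt n$. For each dyadic $r\ge L/20$ there are $O(\sqrt n/r)$ disks of radius about $r$. Propositions \ref{prop:soft} and \ref{prop:wall} give $(\ff-\fp)(\C)\lesssim\sqrt n\,L^{-1/1000}$. By Proposition \ref{prop:loop},
\[
\F(\sigma,m)=\fp(\C)+c_n+O(n^{1/2-c}),
\]
with $c_n$ independent of $Q$ and $U$. The case $Q=|z|^2$, $U=\emptyset$, together with \eqref{gin}, shows that $c_n=O(n^{1/2-c})$. Insert this in \eqref{ZF}, and write \eqref{defp} in the original variables.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hole}]
We use the original variables. Put $q=\Delta Q$ and $\psi(s)=\log(\sqrt{2\pi}\,se^{s^2/2}\Phi(-s))$, which is integrable on $(0,\infty)$. In the wall term of Theorem \ref{thm:Z}, the integrand equals
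\[
\log\frac{2\pi}t-\frac12\log n+\psi\big(t\sqrt{n/q}\big).
\]
The first two terms give the wall part of $nE_K$ and $-\frac12\mu_K(\partial U)\,n\log n$. By dominated convergence, the third gives
\[
\frac{\sqrt n}{4\pi}\int_{\partial U}\sqrt q\int_{a\sqrt{n/q}}^{b\sqrt{n/q}}\psi(s)\,ds\,|dz|=\sqrt n\,\frac{\gamma_-}{4\pi}\int_{\Gamma_-}\sqrt q\,|dz|+o(\sqrt n).
\]
Since $S_K$ has finite perimeter, $\one_{S_K}(\cdot,y)$ tends to $\one_{\Gamma_+}$ in $L^1$ as $y\downarrow0$ outside a null set. The substitution $s=\sqrt{nq}\,y$ gives
\[
\frac n{4\pi}\int_{S_K}\log\Phi\big(\sqrt{nq}\,\dist(z,U)\big)\,q\,d^2z=\sqrt n\,\frac{\gamma_+}{4\pi}\int_{\Gamma_+}\sqrt q\,|dz|+o(\sqrt n).
\]
Subtracting the formula of Theorem \ref{thm:Z} for $K=\C$ completes the proof.
\end{proof}

\end{document}
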